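\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{sublemma}{}[section]
\renewcommand{\thesublemma}{\thesection.\Alph{sublemma}}

\newcommand{\mkf}{\ensuremath{M(K_{5})}}
\newcommand{\mkt}{\ensuremath{M(K_{3,3})}}
\newcommand{\pg}{\ensuremath{\mathrm{PG}(3,2)}}
\newcommand{\gf}[1]{\ensuremath{\mathrm{GF}(#1)}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Excluding $M(K_5)$]{Excluding $M(K_5)$ from binary matroids: sharp density and choosability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple vertically $4$-connected binary matroid with rank $r$ and no \mkf-minor has at most $3r-2$ elements, with exactly four exceptions. The bound is attained for every $r\geq 3$. We deduce that the product of the linear forms representing any simple binary matroid with no \mkf-minor has a monomial in which every exponent is at most seven. This gives list-colouring and group-colouring strengthenings of the Walton--Welsh conjecture that these matroids have critical exponent at most three, and we show that there are exponentially many colourings. We also obtain a choosability version of the critical exponent theorem of Mayhew, Royle, and Whittle for \mkt.
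\end{abstract}

\maketitle

\section{Introduction}

Mayhew, Royle, and Whittle proved the next result. Here $c(M;2)$ is the \emph{critical exponent}: the least $k$ such that some linear map into $\gf{2}^k$ is non-zero on every element of $M$.

\begin{theorem}[\cite{MRW17}]\label{old}
If $M$ is a simple binary matroid with no \mkt-minor, then $|E(M)|\leq 14r(M)/3$ and $c(M;2)\leq 4$. Moreover, $c(M;2)\leq 3$ unless \pg\ is a $3$-connected component of $M$.
\end{theorem}

Both bounds come from a description of the highly connected members of the class \cite{MRW10}. No such description is known for the other Kuratowski graph. Kung \cite{Kun87} showed that a simple rank-$r$ binary matroid with no \mkf-minor has at most $8r$ elements, and hence has critical exponent at most eight; see \cite{NNR23} for larger cliques. Walton and Welsh \cite{WW80} conjectured that the critical exponent is at most three. For cographic matroids this is Jaeger's $8$-flow theorem \cite{Jae76}.

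We determine exactly how dense the highly connected matroids with no \mkf-minor can be. Let $C_{12}$ be the complement of a line in \pg. Let $G_{15}$ be the rank-$5$ matroid represented by the vectors of weight four in $\gf{2}^6$; its points and triangles form the generalised quadrangle of order two. Let $C_{11}$ and $G_{14}$ be their single-element deletions. We call these four matroids \emph{sporadic}.

\begin{theorem}\label{main}
Let $M$ be a simple vertically $4$-connected binary matroid with rank $r\geq 3$ and no \mkf-minor. Then either $|E(M)|\leq 3r-2$, or $M$ is isomorphic to $C_{11}$, $C_{12}$, $G_{14}$, or $G_{15}$.
\end{theorem}

The triangular M\"obius matroid $\Delta_r$ of \cite{MRW10,MRW17} attains the bound for every $r\geq 3$. Vertical $3$-connectivity would not suffice, since gluing copies of $C_{12}$ along triangles produces $9r/2-6$ elements.

Suppose that $M$ is represented over \gf{2} by a matrix $A$ with $r=r(M)$ rows. Define
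\[
P(M)=\prod_{x\in E(M)}(A_{1x}z_1+\cdots+A_{rx}z_r)\in\gf{2}[z_1,\ldots,z_r].
\]

\begin{theorem}\label{poly}
Let $M$ be a simple binary matroid.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $M$ has no \mkf-minor, then $P(M)$ has a monomial in which every exponent is at most $7$.
\item If $M$ has no \mkt-minor, then $P(M)$ has a monomial in which every exponent is at most $15$. We can replace $15$ by $7$ if $M$ also has no \pg-minor.
\end{enumerate}
\end{theorem}

By the Combinatorial Nullstellensatz \cite{Alo99}, this is a choosability theorem. In case (i), take any field of characteristic two, give each $z_i$ a list of eight values, and forbid one arbitrary value for each linear form. Then the $z_i$ can be chosen from their lists so that all the forbidden values are avoided. In the same way, (ii) strengthens the bounds on the critical exponent in Theorem~\ref{old}. We can also count the solutions.

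\begin{theorem}\label{count}
Let $M$ be a simple rank-$r$ binary matroid with no \mkf-minor, represented in $\gf{2}^r$. For every function $f\colon E(M)\to\gf{2}^3$, at least $2^{r/2}$ linear maps $\Phi\colon\gf{2}^r\to\gf{2}^3$ satisfy $\Phi(x)\ne f(x)$ for all $x\in E(M)$.
\end{theorem}

The case $f=0$ says that the characteristic polynomial satisfies $\chi(M;8)\geq 2^{r/2}$, and so implies the Walton--Welsh conjecture. The Fano plane shows that $\gf{2}^3$ cannot be replaced by $\gf{2}^2$.

Section~\ref{claws} provides tools for building \mkf-minors across separations, and Section~\ref{sporadic} treats the sporadic matroids. As in Kung's work, the induction contracts an element that lies in few triangles. We find such an element in Section~\ref{triangles}. The main difficulty is that the contraction can lose connectivity, and we overcome this in Section~\ref{growth}. Section~\ref{critical} contains the proofs of Theorems~\ref{poly} and~\ref{count}. No computer checks are used in our arguments, and \cite{MRW10} is needed only for Theorem~\ref{poly}(ii). We do not obtain a full structural characterisation of the class.

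\section{Separations and claws}\label{claws}

Standard results can be found in \cite{Oxl11}. Until Section~\ref{critical}, matroids are simple and binary unless we say otherwise. We regard such a matroid $M$ as a spanning set of non-zero vectors in a space $V$. \emph{Lines} and \emph{planes} are subspaces of dimension two and three, which we identify with their sets of non-zero vectors when convenient. For non-zero $v\in V$, we write $M/v$ for the set of non-zero images of $M$ in $V/\spn{v}$. If $v\in M$, this is a minor. We say \emph{$K_5$-free} for `having no \mkf-minor'. The \emph{excess} of $M$ is
\[
\eps(M)=|M|-3r(M)+3.
\]
Thus $C_{11}$ and $G_{14}$ have excess two, while $C_{12}$ and $G_{15}$ have excess three.

A \emph{separation} is a pair $(X,Y)$ of subspaces with $M\subseteq X\cup Y$. Its \emph{guts} is $X\cap Y$, its \emph{order} is $\dim(X\cap Y)$, and it is \emph{proper} if $X\ne V\ne Y$. The \emph{interior} of the side $Y$ is $M-X$. Then $M$ is $3$-connected if it has no proper separation of order at most one, and vertically $4$-connected if it has none of order at most two. In the latter case every $M/v$ is $3$-connected. We use the following observations freely.
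\begin{enumerate}[label=(S\arabic*)]
\item If $(X,Y)$ has guts $Q$, then a separation $(A,B)$ of $(M\cap Y)\cup Q$ with $Q\subseteq A$ \emph{extends} to the separation $(X+A,B)$ of $M$. This has the same guts, and is proper if $(A,B)$ is.
\item A triangle, or a set of six points in a plane, lies within one side of any separation.
\item If $M$ is vertically $4$-connected, $(X,Y)$ has order three, and $X\ne V$, then the interior of $Y$ spans $Y$.
\end{enumerate}

\begin{proposition}[Seymour {\cite[(4.1)]{Sey80}}]\label{fill}
Let $(X,Y)$ be a proper separation of a $3$-connected matroid $M$ whose guts is a line $L$. Then $(M\cap Y)\cup L$ is $3$-connected. It is isomorphic to a minor of $M$ unless $|M\cap X|=3$, in which case $M\cap X$ is a triad that is disjoint from $L$ and from every triangle.
\end{proposition}

\begin{proposition}[Asano, Nishizeki, and Seymour \cite{ANS84}; see also \cite{CZ17}]\label{ans}
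If a $3$-connected binary matroid has an $F_7$-minor, then it has one that uses any prescribed triangle.
\end{proposition}

\begin{proposition}[Kung \cite{Kun86}]\label{kung}
If $M$ is $K_5$-free, has no $F_7$-minor, and has rank at least two, then $\eps(M)\leq 0$.
\end{proposition}

In \pg, the complement of \mkf\ is a $5$-circuit. Hence
\begin{equation}\label{crit}
\text{$M\subseteq\pg$ is $K_5$-free if and only if its complement has a $3$- or $4$-circuit.}
\end{equation}
Let $L_\infty$ be the line missing from $C_{12}$. Its three other cosets are the \emph{classes} of $C_{12}$. Deleting two points $x,y$ from different classes gives $\Delta_4$. The three points other than $x+y$ in the remaining class are its \emph{rim}. The rim is independent, and each rim element $w$ lies in exactly two triangles and satisfies $\Delta_4/w\cong F_7$. Deleting a triangle from $C_{12}$ gives $M^*(K_{3,3})$.

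\begin{lemma}\label{rank4}
A $K_5$-free matroid of rank four is either covered by two planes, or is isomorphic to $C_{12}$, $C_{11}$, $\Delta_4$, or $M^*(K_{3,3})$.
\end{lemma}

\begin{proof}
If the complement contains a $4$-circuit, then the matroid is covered by two planes. Otherwise it is $C_{12}-S$, where $L_\infty\cup S$ has no $4$-circuit. So $S$ meets each class at most once, and is a triangle if $|S|=3$.
\end{proof}

A \emph{claw} on a plane $Q$ is a set of four independent vectors in one coset of $Q$. Its sum is a point $p$ of $Q$. Contracting an element of the claw leaves a basis of $Q$ with sum $p$, and all four such bases arise in this way. Such a basis has one point on each line of $Q$ through $p$, and two of its points can be prescribed. The next lemma is immediate from \eqref{crit}.

\begin{lemma}\label{k5}
Let $p$ be a point of a plane $Q$. Suppose that $M$ contains $Q-p$ and a rank-$4$ subset $D$ of a coset of $Q$. If $p\in M$, or if $D$ meets four cosets of $\spn p$, then $M$ has an \mkf-restriction. The second condition holds exactly when $D$ contains a claw with sum $p$.
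\end{lemma}

A set $I$ \emph{yields} a claw on $Q$, or a subset of $Q$, if this appears in the image of $I$ after contracting some $Z\subseteq I$ with $\spn Z\cap Q=0$. A side of a separation yields whatever its interior yields. Contractions on the two sides can be performed independently.

A \emph{bridge} of a subspace $W$ is a component $B$ of the (not necessarily simple) matroid that $M-W$ represents in $V/W$. Its \emph{attachment} $\spn B\cap W$ is the guts of the separation $(\spn B,W+\spn{M-B})$. So if $M$ is vertically $4$-connected and $\dim W\geq 3$, then every attachment has dimension at least three.

\begin{lemma}\label{claw}
A bridge whose attachment is a plane $Q$ yields a claw on $Q$. In particular, in a vertically $4$-connected matroid, both sides of a proper separation of order three yield claws on the guts.
\end{lemma}

\begin{proof}
Allowing parallel elements, delete and contract elements of the bridge $B$ for as long as it spans $Q$ and represents a connected matroid $N$ modulo $Q$. At the end $N/b$ is disconnected for each $b\in B$, so $N\backslash b$ is connected, by a theorem of Tutte. Thus $B-b$ does not span $Q$, and $b$ is a coloop of $B$. Hence $B$ is independent. Now $N^*$ is a connected binary matroid of rank three with no connected single-element deletion. It is therefore a $4$-circuit, so $B$ is a claw.
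\end{proof}

\begin{lemma}\label{restr}
A vertically $4$-connected $K_5$-free matroid has no non-spanning restriction isomorphic to $F_7$ or $\Delta_4$.
\end{lemma}

\begin{proof}
For $F_7$, apply Lemmas~\ref{k5} and~\ref{claw}. Let $W$ be spanned by $\Delta_4$, and let $A$ be the attachment of a bridge of $W$. If $A+\spn w=W$ for a rim element $w$, we contract $w$ and argue as for $F_7$. Otherwise $A$ is the plane spanned by the rim, which contains $L_\infty$. Then the bridge yields a point of $L_\infty$. Adding this to $\Delta_4$ creates \mkf, by \eqref{crit}.
\end{proof}

The next lemma controls the sum of a claw. The exchange in its proof is of the kind familiar from blocking-sequence arguments.

\begin{lemma}\label{rich}
Let $(X,Y)$ be a separation of a vertically $4$-connected matroid $M$, whose guts is a plane $Q$. Let $p$ be a point of $Q$ and let $J=(M\cap Y)\cup Q$. If $J/p$ has an $F_7$-minor, then $Y$ yields a claw with sum $p$.
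\end{lemma}

\begin{proof}
A \emph{model} is a pair $(Z,K)$ of disjoint subsets of $J-Q$ such that $Z$ is independent modulo $Q$, the contraction $J/Z$ has rank four, and $K$ consists of four elements that, in $J/Z$, lie outside $Q$ and are distinct modulo $p$. The sum of $K$ in $J/Z$ is $0$ or $p$, and we need a model with sum $p$.

By (S1), $J$ is vertically $4$-connected. Proposition~\ref{ans}, applied to $J/p$, gives a model. Write $\lambda_J(A)=r(A)+r(J-A)-r(J)$, and let $\kappa_J(K,Q)$ be the minimum of $\lambda_J(A)$ over $K\subseteq A\subseteq J-Q$. Then $\kappa_J(K,Q)=3$. We show that any binary matroid $J\supseteq Q$, simple or not, that has a model with $\kappa_J(K,Q)=3$ has a model with sum $p$. Take a minimal counterexample.

Suppose that some $w\notin K$ lies outside $Q$ in $J/Z$. There $w$ equals $x$ or $x+p$ for some $x\in K$. In the second case, exchanging $x$ for $w$ gives sum $p$. So $w$ and $x$ are parallel in $J/Z$. In this situation let $\circ$ denote deletion.

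If there is no such $w$, then $K$ is a cocircuit. As $\lambda_J(K)\geq3$, it is independent. Its sum is therefore the sum of a non-empty subset of $Z$. Choose $w$ in this subset. A functional that is $1$ on $w$ and vanishes on $Q\cup(Z-w)$ is $1$ on an odd number of elements of $K$. By adding the functional with support $K$ if necessary, we make it $1$ on a single $x\in K$. Thus $w$ and $x$ are in series in $(J/(Z-w))|(Q\cup K\cup w)$. In this situation let $\circ$ denote contraction.

In both cases $K$ belongs to a model in $J\circ w$, and $(K-x)\cup w$ belongs to a model in $J\circ x$. By minimality there are sets $A_1\supseteq K$ and $A_2\supseteq(K-x)\cup w$, disjoint from $Q$, with $\lambda_{J\circ w}(A_1)\leq 2$ and $\lambda_{J\circ x}(A_2)\leq2$. Submodularity gives
\[
\lambda_{J\circ w\circ x}(A_1\cap A_2)+\lambda_J(A_1\cup A_2)\leq 4.
\]
(For deletion the four matroids have equal rank, and contraction is the dual case.) The first term is at least two, since the span of $K-x$ contains a line of $Q$ in a minor of $J\circ w\circ x$. The second is at least three, a contradiction.
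\end{proof}

\section{The sporadic matroids}\label{sporadic}

Label each element of $G_{15}$ by the pair $ij$ of coordinates where it vanishes. The triangles are the partitions of $\{1,\ldots,6\}$ into pairs, and we call two elements \emph{adjacent} if they share a triangle. The following facts are easily checked.
\begin{enumerate}[label=(G\arabic*)]
\item An element of $G_{15}$ outside a triangle is adjacent to exactly one element of that triangle.
\item $G_{15}/ij\cong C_{11}$. The neighbours of $ij$ form the $3$-point class. The other pairs containing $i$ form one $4$-point class, and those containing $j$ form the other.
\item Deleting a triangle from $G_{15}$ leaves the bond matroid of the cube.
\item If $J\in\{C_{12},G_{15}\}$, then all cocircuits of $J$ have size at least six. If $L$ is a triangle of $J$, then $J-L$ is spanning and vertically $4$-connected, and its cocircuits have size at least four.
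\end{enumerate}
In particular, the sporadic matroids are $K_5$-free and vertically $4$-connected.

If $e\in R$, then a \emph{lift} of a point of $R/e$ is a preimage in $R$. The point is \emph{doubled} if it has two lifts. Doubled points correspond to triangles containing $e$.

When $R$ has rank five and $Q$ is a plane, a complement of $Q$ identifies each of the three other cosets of $Q$ with $Q$. Then $R-Q$ is described by three sets $A,B,C\subseteq Q$, which may contain zero. Changing the complement translates them by three vectors that sum to zero. Contracting $a\in A$ adds $A+a$ to $R\cap Q$, and leaves the set $D_a=B\cup(C+a)$ in the remaining coset. We define $D_b$ and $D_c$ similarly. Such a set matters only up to translation. We call it \emph{flat} if it lies in a coset of a line; otherwise it represents a set of rank four.

\begin{lemma}\label{side}
Let $L$ be a triangle of $J\in\{C_{12},G_{15}\}$. Suppose that $e\in R$, and that $R/e$ is a subset of $J$ that misses at most one point of $J-L$. Let $Q$ be the plane that is the preimage of $L$, and assume that $I=R-Q$ spans $R$.
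\begin{enumerate}[label=\textup{(\roman*)}]
\item $I$ yields five points of $Q-e$.
\item If $R/e$ misses at most one point of $J$, then $I$ yields $Q-R$.
\item If $R/e$ misses at most one point of $J$, and two points of $L$ are doubled, then $R$ has an \mkf-minor.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $J=G_{15}$. Let $z$ be a missing point, chosen outside $L$ if possible; if nothing is missing, take any $z\in L$. There are four points $x\notin L$ adjacent to $z$ such that the triangle through $x$ and $z$ avoids $L-z$. For each of them, let $x'$ be the other point outside $L$ on the triangle through $x$ that meets $L$. Suppose that, for two choices of $x$, deleting the lifts of $x'$ from $I$ leaves a subset of a hyperplane. By (G4) the two hyperplanes coincide, and then they contain $I$. So we can choose $x$ such that $I$ still spans without the lifts of $x'$. By (G2), contracting a lift of $x$ now preserves all the hypotheses, with $C_{12}$ in place of $G_{15}$. (The point $z$ is restored by the contraction.)

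So let $J=C_{12}$. Its points are the pairs $(i,\lambda)\in L\oplus L_\infty$ with $i\ne0$. We call $i$ the \emph{index}, and write $L=\{1,2,3\}$. Use a complement of $Q$ that projects onto $L_\infty$. We can assume that the indices occurring in $A$, and in $B$, are $1,2,3$, and that at least two of these occur in $C$. An element of $A\cup B$ is \emph{valid} if its index occurs in $C$.

Suppose that $a\in A$ and $b\in B$ are valid and that $D_a$ and $D_b$ are flat. Then $B\cup C\cup a$ and $A\cup C\cup b$ lie in hyperplanes. These coincide, since $C\cup\{a,b\}$ has rank at least four. This is impossible, as $I$ spans. So we can assume that $D_a$ is not flat for any valid $a\in A$. For such an $a$, all of the indices $0,1,2,3$ occur in $D_a$, so $D_a$ contains a claw with sum $e$. Thus $I$ yields the non-zero vectors in $A+a$, together with any basis of $Q$ with sum $e$. This proves (i).

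Choose $a_i\in A$ and $b_i\in B$ of index $i$. For (ii), number the indices so that any missing point has index $3$. Then $a_1$ and $a_2$ are valid, and $R\cap Q$ contains points $y_1,y_2$ of indices $1,2$. If $a_1+a_2=y_1+y_2$, we contract $a_1$ and use the basis containing $y_1+e$ and $y_2+e$. Otherwise, by symmetry, $a_1+a_3=y_2+e$. We then contract $a_1$ and use the basis containing $y_1+e$ and $a_1+a_2+e$.

For (iii), let the doubled points have indices $1$ and $2$. Put $\alpha=a_1+a_2$ and $\beta=b_1+b_2$. We claim that $\alpha\ne\beta$, assuming that $R$ is $K_5$-free. Contracting $a_1$ or $a_2$ gives all of $Q$ except possibly $p=\alpha+e$. Take $c\in C$ of index $1$ or $2$. If $\alpha=\beta$, then $b_1,b_2,c+a_1,c+a_2$ represent the four cosets of $\spn p$, and $b_3$ shares a coset with one of the last two. So $D_a$ meets all four cosets for some $a\in\{a_1,a_2\}$. By Lemma~\ref{k5}, $D_a$ is flat, so it is the whole affine plane through $b_1,b_2,b_3$. Then index $0$ occurs in $D_a$, so $a$ is valid. This contradiction proves the claim.

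Suppose that all three indices occur in $C$, and define $\gamma$ from $C$ in the same way. By symmetry, at most one of $A,B,C$ has an element $x$ with $D_x$ flat. So two of $\alpha,\beta,\gamma$ differ from both of the others. But only two vectors of $Q$ have index $3$. Hence $C$ misses an index, so $L\subseteq R/e$ and one of $\alpha,\beta$ is in $R\cap Q$. If it is $\beta$, then contracting $a_1$ or $a_2$ completes $Q$, so $D_{a_1}$ and $D_{a_2}$ are flat. Thus $c+a_1$ and $c+a_2$ lie in the affine plane through $b_1,b_2,b_3$, which forces $\alpha=\beta$. The other case is identical, with $A$ and $B$ exchanged.
\end{proof}

\begin{lemma}\label{two}
Let $R$ be $K_5$-free, let $e\in R$, and suppose that $R/e$ is $C_{11}$ or $C_{12}$. Let $x$ and $y$ be distinct doubled points.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $x$ and $y$ are in different classes, then the lifts of all points off the line $\spn{x,y}$ lie in a hyperplane avoiding $e$. In particular, none of those points is doubled.
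\item If they are in the same class, then that class has three points and $R$ is $G_{14}$ or $G_{15}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{side}(iii). For (ii), take coordinates over the preimage $\Pi$ of $L_\infty$. Then $R\cap\Pi=\{e\}$, and $A,B,C$ correspond to the classes. Let $A$ contain the lifts of $x$ and $y$. By (i), $B$ and $C$ have no doubled points. We can assume that $|C|=4$, and that one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $A$ meets all four cosets of $\spn e$. After deleting elements, $|A|=6$.
\item $A$ meets three of these cosets, and $|B|=4$. Let $a_3\in A$ be a lift of neither $x$ nor $y$.
\end{enumerate}
For every $a\in A$, the points of $\Pi$ missing from $R/a$ are independent. So $|D_a|\leq6$, by \eqref{crit}.

Suppose that $C$ is flat. In the same way, $|A\cup(B+c)|\leq 6$ for all $c\in C$. This gives $B+C\subseteq A$ in case (a), and $B=a_3+C$ in case (b). Either way, $B$ lies in a translate of $C$. Then one lift $a$ of $x$ has $|D_a|\geq7$. So $C$ is not flat, and is a claw with sum $e$. In case (b), so is $B$.

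In case (a), let $A=\Pi-\{m_1,m_2\}$ and $p=m_1+m_2+e$. Contracting $m_1+e$ or $m_2+e$ gives $\Pi-p$. Now $C$ meets exactly three cosets of $\spn p$, while $B$ meets both cosets of $\spn{e,p}$. The two choices of $a$ differ by $p+e$, so for one of them $C\cup(B+a)$ meets all four cosets of $\spn p$. This contradicts Lemma~\ref{k5}.

In case (b), the claws $B$ and $C$ are translates, so we can choose the complement to make $B=C$. Then $e\notin A$, as otherwise $|D_e|=8$. Suppose that $0\in A$, so that $a_3=0$. A lift $a$ of $x$ equals $c_1+c_2$ for some $c_1,c_2\in C$. The complement of $R/a$ consists of $c_1+e$ and $c_2+e$, and three points of $\Pi$ with sum $a$. This is a $5$-circuit, contrary to \eqref{crit}. Hence $A\subseteq\Pi-\spn e$. The configuration with $A=\Pi-\spn e$ is $G_{15}$: take $e=56$, let $B$ and $C$ consist of the pairs $i5$ and $i6$ with $i\leq 4$, and let $A$ consist of the neighbours of $e$.
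\end{proof}

\begin{lemma}\label{lift}
Let $M$ be vertically $4$-connected and $K_5$-free, with $\eps(M)\geq2$. If $e\in M$ is in at most two triangles and $M/e$ is sporadic, then $M$ is sporadic.
\end{lemma}

\begin{proof}
Either two points are doubled, or one is doubled and $M/e$ is $C_{12}$ or $G_{15}$. Note that $M$ is not covered by a hyperplane and a plane. So Lemma~\ref{two} deals with two doubled points when $r(M)=5$. We show that the other cases are impossible.

\emph{Case 1: $M/e=C_{12}$, with one doubled point.} In the coordinates of the last proof we can take $A=\ell\cup\{0,e\}$, where $\ell$ is a line avoiding $e$. Write $B=\{y+\beta(y)e\}$ and $C=\{y+\gamma(y)e\}$, where $y$ ranges over the four vectors in $\ell$. For each vector $a$ in $\ell$, put $E_a=\{y:\beta(y+a)=\gamma(y)\}$. Applying \eqref{crit} to $M/a$ shows that $|E_a|\geq2$, and that
\begin{equation}\label{ea}
\text{if $a\ne0$ and $E_a=\{y,y'\}$, then $\gamma(y)=\gamma(y')$ if and only if $y+y'=a$.}
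\end{equation}
A function on $\ell$ is either affine, or differs from a constant at exactly one vector.

Let $\beta$ and $\gamma$ both be affine. If their linear parts differ, then $|E_a|=2$, and neither $y+y'$ nor $\gamma(y)+\gamma(y')$ depends on $a$. This contradicts \eqref{ea}. So the linear parts agree, and as no $E_a$ is empty, $\beta$ and $\gamma$ are the same constant. If exactly one function is affine, then every $|E_a|$ is odd, and so equals three. Then that function is constant, and the other differs from it at one vector. Finally, let $\beta$ and $\gamma$ differ from constants at $u$ and $v$ respectively. The constants agree, since $E_{u+v}\ne\emptyset$. Also $u=v$, or else \eqref{ea} fails for $a\notin\{0,u+v\}$.

In every case $\beta$ and $\gamma$ equal a common constant away from one vector $u$. So a hyperplane contains all of $M$, apart from $e$ and some lifts of the triangle with coordinates $(0,u,u)$. These lie in a plane, a contradiction.

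\emph{Case 2: $M/e=G_{15}$, with one doubled point $x$.} Take a triangle $L$ through $x$. The lifts of $G_{15}-L$ span $M$. By (G3), the cycles of $G_{15}-L$ are generated by triangles. So some triangle $\{a,b,b'\}$ avoiding $x$ is \emph{odd}, meaning that its lifts sum to $e$. Let $a$ be adjacent to $x$, on the triangle $T$. If we contract the lift of $b$, then $a$ and $x$ become doubled points in different classes of $C_{11}$. By Lemma~\ref{two}(i), a hyperplane $H$ avoiding $e$ contains the lifts of all points outside $T\cup b'$. The lift of $b'$ is not in $H$, or $H$ and a plane would cover $M$. So the other two triangles through $b'$ are odd. Contracting the lift of $b'$ gives two doubled points in one class and a third in another, contrary to Lemma~\ref{two}(i).

\emph{Case 3: $M/e$ is $G_{14}$ or $G_{15}$, with two doubled points.} By Lemma~\ref{side}(iii) they are not adjacent, so we take them to be $12$ and $13$. Suppose that no point is missing, or that the missing point is not $14$, $15$, or $16$. Then contracting one of these three points from $M/e$ gives $C_{11}$, with $12$ and $13$ in one $4$-point class. This contradicts Lemma~\ref{two}(ii). So we can assume that $14$ is missing. By contracting the lift of $23$ and applying Lemma~\ref{two}(i), we find a hyperplane containing all of $M$ except $e$ and one lift of each of $12$ and $13$. Thus $M$ has a triad, a contradiction.
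\end{proof}

\section{Elements in few triangles}\label{triangles}

Albar, Gon\c{c}alves, and Ram\'irez Alfons\'in \cite{AGR16} showed that a binary matroid with every element in three triangles has an $F_7$- or \mkf-minor. We need a version that allows $F_7$-minors. We use connected hyperplanes, as in the work of Tutte and of Bixby and Cunningham on non-separating cocircuits, and Kung's bond graphs \cite{Kun86}.

\begin{lemma}\label{indep}
Let $T$ be a triangle in a $3$-connected matroid $N$ with rank at least three and no $F_7$-minor. Then $N$ has an independent cocircuit disjoint from $T$.
\end{lemma}

\begin{proof}
Choose a maximal proper subspace $H\supseteq T$ such that $N\cap H$ is connected and spans $H$. Suppose that $H$ is not a hyperplane. Call a circuit of $N-H$ modulo $H$ \emph{linked} if its sum is non-zero. By maximality, every linked circuit spans modulo $H$. As $N$ is simple, there are thus no parallel pairs modulo $H$. As $N$ is connected, there is a linked circuit $C$. Any further element of $N-H$ would split $C$ into two non-spanning circuits, one of them linked. So $(H,\spn C)$ is a proper separation of order one, a contradiction. Hence $H$ is a hyperplane.

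It remains to show that a matroid $N$ with a connected hyperplane $H$, and a circuit $C$ disjoint from $H$, has an $F_7$-minor. Note that $|C|$ is even and at least four. Let $h\in N\cap H$, and if $|C|=4$, assume that $h\notin\spn C$. Deleting or contracting $h$ keeps the hyperplane connected, and in either case $C$ still contains a circuit of size at least four. So in a minimal example $|C|=4$, and $N\cap H$ is a connected spanning subset of the line $\spn C\cap H$. Then $N\cong F_7$.
\end{proof}

A \emph{root} of $M$ is a subset that is empty, a singleton, or a triangle.

\begin{lemma}\label{bond}
Let $M$ be vertically $4$-connected and $K_5$-free, with rank at least five and root $T$. If a non-empty cocycle $D$ is independent or has rank four, then some element of $D-T$ is in at most two triangles.
\end{lemma}

\begin{proof}
By connectivity, $r(D)\geq4$. A triangle that meets $D$ does so in two elements. Join $x,y\in D$ when $x+y\in M$, so that the degree of $x$ is its number of triangles. If $D$ is independent, then adding an apex to this graph gives a graphic restriction of $M$. So the graph has no $K_4$-minor, and therefore has two non-adjacent vertices of degree at most two. One of them is not in $T$.

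Now let $r(D)=4$, and put $R=M\cap\spn D$. By Lemmas~\ref{rank4} and~\ref{restr}, either $R\cong M^*(K_{3,3})$, and we are done, or $R$ is covered by planes $\Pi_1$ and $\Pi_2$. We can assume that $T\cap D\subseteq\Pi_2$. An element of $D-\Pi_2$ has all its triangles in $\Pi_1$. It has at most two, since $\Pi_1\not\subseteq M$.
\end{proof}

\begin{proposition}\label{low}
Let $M$ be vertically $4$-connected and $K_5$-free, with rank at least three and root $T$. If every element of $M-T$ is in at least three triangles, then $M$ is $F_7$, $C_{11}$, $C_{12}$, or $G_{15}$.
\end{proposition}

\begin{proof}
We use induction on the rank. Rank three is clear, and rank four follows from Lemma~\ref{rank4}. Let $r(M)\geq5$.

\begin{sublemma}\label{nok4}
No plane contains six elements of $M$.
\end{sublemma}

Suppose that $Q_0$ does. Choose a separation $(X,Y)$ of order three with $Q_0\subseteq X\ne V$, and with $\dim Y$ as small as possible. Let $Q$ be its guts. By (S1), no separation of $(M\cap X)\cup Q$ of order at most two has $Q_0$ on one side and $Q$ on the other. By Tutte's Linking Theorem, we can contract elements in $X$ so as to identify $Q_0$ with $Q$. This gives a minor $M_1$ consisting of $M\cap Y$ and at least six points of $Q$. It is vertically $4$-connected, so by Lemma~\ref{restr} it misses a point $p$ of $Q$.

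Lemma~\ref{bond}, applied to the interior of $Y$, shows that $\dim Y\ne4$. For $x\in M_1-Q$, the matroid $M_1/x$ is vertically $4$-connected, since a separation showing otherwise would give a smaller $Y$. Hence $x+p\notin M_1$, by Lemma~\ref{restr}. Also $M_1/p$ has no $F_7$-minor, by Lemmas~\ref{rich} and~\ref{k5}. So $M_1/p$ has an independent cocircuit avoiding the image of $Q$, by Lemma~\ref{indep}. Its preimage is an independent cocycle of $M$, contrary to Lemma~\ref{bond}. This proves~\ref{nok4}.

Choose $e\in M-T$, let $N=M/e$, and let $T'$ be the image of $T$. By~\ref{nok4}, distinct triangles avoiding $e$ have distinct images, and no triangle of $N$ has two doubled points. So each point of $N-T'$ is in at least three triangles, and in at least four if it is doubled.

Suppose that $N$ is vertically $4$-connected. By induction it is $C_{11}$, $C_{12}$, or $G_{15}$. There are at least three doubled points, and at most one is in $T'$. So $N\not\cong G_{15}$. Lemma~\ref{two} now shows that the doubled points lie in one class, and that $M\cong G_{15}$.

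Otherwise, choose a proper separation $(A,B)$ of $N$ of order two, with $T'\subseteq A$ and $B$ minimal. Let $L$ be its guts, and let $(X,Y)$ be its preimage, with guts $Q$. Then $J=(N\cap B)\cup L$ is vertically $4$-connected. Some element of $N\cap A$ is in a triangle, so $J$ is a minor of $N$, by Proposition~\ref{fill}. By induction with root $L$, it is $F_7$, $C_{11}$, $C_{12}$, or $G_{15}$. In the first case the interior of $Y$ contradicts Lemma~\ref{bond}.

In the other cases, we claim that $N\cap B$ misses at most one point of $C_{12}$ or $G_{15}$. Indeed, a missing point of $G_{15}$ has a neighbour outside $L$, and this would be left with at most two triangles. If $y\in L$ and $z$ are missing from $C_{12}$, the same is true of a point of $J-L$, other than $y+z$, in a class containing neither $y$ nor $z$. So Lemma~\ref{side}(ii) shows that $Y$ yields $Q-M$. As $X$ yields a claw, this contradicts Lemma~\ref{k5}.
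\end{proof}

\section{The growth-rate of the vertically $4$-connected matroids}\label{growth}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ be a counterexample of least rank. Then $\eps(M)\geq2$, and $r(M)\geq5$ by Lemma~\ref{rank4}. Choose $e\in M$ in as few triangles as possible, say $k$. Proposition~\ref{low} gives $k\leq2$. Let $N=M/e$, so that $\eps(N)=\eps(M)+2-k\geq2$. By Lemma~\ref{lift} and minimality, $N$ is not vertically $4$-connected.

A \emph{cut} is a separation $(X,Y)$ of $M$ whose guts is a plane $Q$ containing $e$. Bars denote images modulo $e$, and we write $L=\overline Q$ and $j=|N\cap L|$. Proper cuts correspond to proper separations of $N$ of order two. Put
\[
N_X=(N\cap\overline X)\cup L,\qquad u(X)=\eps(N_X),\qquad w(X)=|M-Y|-3(\dim X-3).
\]
Then $w(X)-u(X)$ is the number of doubled points in $\overline X-L$, and
\begin{equation}\label{sum}
u(X)+u(Y)+j=\eps(N)+3\geq 7-k\geq5.
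\end{equation}

Each side $X$ of a proper cut has $|N\cap\overline X|\geq4$. Otherwise $N\cap\overline X$ is a triad that meets no triangle. One of its points is doubled, by (S3), so $k\geq1$. Another is not doubled, and its lift is in no triangle, contrary to the choice of $e$. Hence $N_X$ and $N_Y$ are minors of $N$, by Proposition~\ref{fill}.

Call a side $X$ of a proper cut \emph{rich} if $N_X$ has an $F_7$-minor. If $X$ is not rich, then $u(X)\leq0$, by Proposition~\ref{kung}. If $X$ is rich, then it yields every basis of $Q$ with sum $e$, by Lemma~\ref{rich}.

\begin{sublemma}\label{six}
Let $(X,Y)$ be a proper cut. If $X$ yields a set $P\subseteq Q$ with $|P\cup(M\cap Q)|\geq6$, then $w(Y)\leq1$ or $\dim Y=4$. In either case $u(Y)\leq1$.
\end{sublemma}

\begin{proof}
The minor $(M\cap Y)\cup P$ is vertically $4$-connected and has excess at least $w(Y)$. No plane contains six points of $G_{15}$, so the claim follows from the minimality of $M$.
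\end{proof}

\begin{sublemma}\label{jone}
If $X$ is rich and $u(X)\leq1$, then $j\leq1$.
\end{sublemma}

\begin{proof}
By \eqref{sum}, $Y$ is rich. Suppose that $j\geq2$. Some basis with sum $e$ brings the number of points in $Q$ to at least six, so~\ref{six} applies in both directions. By \eqref{sum}, $j=3$ and $k=2$. As $Y$ yields a claw, $Q-M$ is not contained in a basis with sum $e$. Therefore $Q-M$ is a line $\ell$, and no point of $L$ is doubled. Since $u(X)=u(Y)=1$, we can assume by symmetry that $w(Y)\geq2$. So $\dim Y=4$, and the interior $D$ of $Y$ has at least five elements. Thus $D$ contains a coset of a line $\ell'$ of $Q$. If $\ell'=\ell$, then $Y$ yields $\ell$ and $X$ yields a claw. Otherwise take $p\in\ell-\ell'$. Then $X$ yields $\ell-p$, and $D$ meets four cosets of $\spn p$. Both cases contradict Lemma~\ref{k5}.
\end{proof}

\begin{sublemma}\label{utwo}
Every rich side $X$ has $u(X)\geq2$.
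\end{sublemma}

\begin{proof}
Take a counterexample $(X,Y)$ with $\dim X$ as large as possible. Then $j\leq1$ and $u(Y)\geq4-j\geq3$. If $j=1$, fix $y\in(M\cap Q)-e$. A basis $\beta$ of $Q$ is \emph{admissible} if it has sum $e$ and, when $j=1$, contains $y+e$.

For admissible $\beta$, consider the minor $M_\beta=(M\cap Y)\cup\beta$. If $d$ points of $L$ are doubled, then $|\beta-M|=3-d\geq w(X)$. So $\eps(M_\beta)\geq\eps(M)\geq2$. Also $M_\beta$ is not sporadic, since $M_\beta/e=N_Y$ has excess at least three. Hence $M_\beta$ has a proper separation of order at most two.

Let $(U,U')$ be any such separation, with $e\in U$. By (S1), neither side contains $Q$. So both sides meet $Q$ in lines, and each line contains two points of the $4$-circuit $\beta\cup e$. Thus $e\notin U'$, and if $j=1$, the lines meet in $y$. By (S3), neither $U$ nor $U'$ lies in $Q$. Now $(X+U',U)$ is a separation of $M$ with guts $\spn e+(U\cap U')$, and both its sides have dimension at least three. So it is a cut, and $(U,U')$ has order exactly two. In particular, $M_\beta$ is $3$-connected.

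Fix $\beta$ and $(U,U')$. Choose a cut $(X',Y')$ with
\[
X\subsetneq X'\quad\text{and}\quad M\cap U\subseteq Y'\subseteq Y,
\]
and with $\dim X'$ as small as possible. The cut $(X+U',U)$ is a candidate, and we choose it if the minimum is $\dim V$. Let $Q'$ be the guts, let $L'=\overline{Q'}$, and put
\[
W=X'\cap Y,\qquad J=(N\cap\overline W)\cup L\cup L'.
\]

\emph{Step 1: $J$ is vertically $4$-connected and $L\ne L'$.} The elements of $M$ outside $X\cup Y'$ lie in $U'$, so they do not span $e$. By (S3), they do not include the interior of a side of any proper cut. Hence $Q\ne Q'$, as otherwise $(X+Y',W)$ would be such a cut. Suppose that $(\overline A,\overline B)$ is a proper separation of $J$ of order at most two, where $Q\subseteq A$ and $e\in B$. If $Q'\subseteq A$, then $(X+A+Y',B)$ is a cut of the kind just excluded. If $Q'\subseteq B$, then $(X+A,B+Y')$ contradicts the choice of $X'$.

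\emph{Step 2: $J$ is isomorphic to a minor of $M$.} If $X'\ne V$, apply Proposition~\ref{fill} twice, starting with $N$. Otherwise $Y'=U$, and projection from $e$ maps $(M_\beta\cap U')\cup(U\cap U')$ isomorphically onto $J$. So we can apply Proposition~\ref{fill} to $M_\beta$, unless $|M_\beta\cap U|=3$. In that event $j=0$ and $M\cap U=\{e,g\}$ for some $g$. Then $u(Y)\geq4$, so $N_Y$ is not vertically $4$-connected. This gives a proper cut $(X'',Y'')$ with $X\subsetneq X''$ and $Y''\subseteq Y$. The interior of $Y''$ spans $e$, so it is not contained in $U'$, and therefore contains $g$. This contradicts the choice of $X'$.

\emph{Step 3: $J$ is $C_{12}$ or $G_{15}$, and $L$ meets $L'$.} Let $\mu$ be the number of points of $L-L'$ that are not in $N$. Counting gives
\[
u(X')=u(X)+\eps(J)-\mu.
\]
We have $\mu\geq2$, since $\overline y\in L'$ when $j=1$. If $X'=V$, then $u(X')\geq2$ by \eqref{sum}. Otherwise $X'$ is rich, because $N_X$ is a minor of $N_{X'}$ by Proposition~\ref{fill}. Then $u(X')\geq2$ by the choice of $X$. So $\eps(J)\geq\mu+1\geq3$. By the minimality of $M$, we have $\eps(J)=3$ and $\mu=2$, which gives the assertion.

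\emph{Step 4: a second basis.} Let $\ell=U'\cap Q$. Adding $e$ to the three points of $\ell$ gives an admissible basis $\beta_2$. Take a separation $(U_2,U_2')$ of $M_{\beta_2}$ as above. The line $U_2'\cap Q$ contains two points of $\beta_2$, so it is not $\ell$. The separation $(\overline{U_2},\overline{U_2'})$ of $N_Y$ has as its guts a line $L_2$ that meets $L$. By (G4), the subset $J-L'$ of $N_Y$ spans $\overline W$ and is vertically $4$-connected, so it lies in one side. As $L\not\subseteq\overline{U_2}$, we get $\overline W\subseteq\overline{U_2'}$. Similarly $\overline W\subseteq\overline{U'}$.

So $W\cap U'$ and $W\cap U_2'$ are hyperplanes of $W$ avoiding $e$. The sum of their functionals is a functional on $\overline W$ that is non-zero on $L$. Let $S$ be its support in $J$. A point of $J$ outside $L\cup L'\cup L_2$ has a lift in $U'\cap U_2'$. Hence $S\subseteq L\cup L'\cup L_2$. Each line contains at most two points of $S$, and $|S|\geq6$ by (G4). So the three lines meet $S$ in disjoint pairs. It follows that $L'$ and $L_2$ both pass through the unique point $z$ of $L-S$. Then $J/z$ has a cocycle of size three. But $J/z$ is $F_7$ or $C_{11}$, a contradiction.
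\end{proof}

There is a proper cut, so by \eqref{sum} there is a rich side. Choose a proper cut $(X,Y)$ in which $X$ is a minimal rich side. By~\ref{utwo}, $u(X)\geq2$. Choose a minimal subspace $W$ with $Q\subsetneq W\subseteq X$ such that every bridge of $\overline W$ in $N_X$ has a line as its attachment. Let $J$ consist of $N_X\cap\overline W$ and all these lines. Then $J$ is a minor of $N$, by repeated use of Proposition~\ref{fill}. It is vertically $4$-connected, since otherwise the side containing $L$ of a proper separation of order two would give a smaller $W$.

Each of these bridges gives a side properly contained in $X$. Such a side is not rich, so its value of $u$ is at most zero. Therefore
\[
2\leq u(X)\leq|(N\cap\overline W)-L|-3(\dim\overline W-2)\leq\eps(J).
\]
So $J$ is sporadic. It is a spanning restriction of some $J^+\in\{C_{12},G_{15}\}$, and $N$ misses at most $3-u(X)\leq1$ points of $J^+-L$.

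To apply Lemma~\ref{side}, we need $I=(M\cap W)-Q$ to span $W$. Suppose that it does not, so that it spans a hyperplane of $W$ avoiding $e$. By (S3), some bridge has an attachment $L_1\ne L$. The corresponding side yields a claw on the preimage $Q_1$ of $L_1$. So it yields any chosen point of $Q_1$, with at most one exception. At least two points of $Q_1$ lie outside $Q\cup\spn I$. We can therefore add one of them to $I$ by contracting within that side, and then $I$ spans $W$.

Now Lemma~\ref{side}(i) and~\ref{six} give $u(Y)\leq1$. By~\ref{utwo}, $Y$ is not rich, so $u(Y)\leq0$. By \eqref{sum}, $N$ misses at most $(3-u(X))+(3-j)\leq1$ points of $J^+$. So $X$ yields $Q-M$, by Lemma~\ref{side}(ii). As $Y$ yields a claw, Lemma~\ref{k5} gives an \mkf-minor. This contradiction proves the theorem.
\end{proof}

\section{Choosability and critical exponents}\label{critical}

In this section contractions are not simplified. A loopless binary matroid of positive rank is an \emph{$m$-layer} if either
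\begin{enumerate}[label=(L\arabic*)]
\item it has rank one and at most $m$ elements, or
\item it consists of three independent sets and at most one further element, which is parallel to a member of one of those sets.
\end{enumerate}

\begin{lemma}\label{layers}
Let $M$ be a simple binary matroid. If $M$ has no \mkf-minor, then it has a chain of flats $\emptyset=F_0\subset\cdots\subset F_s=E(M)$ in which every $(M|F_i)/F_{i-1}$ is a $6$-layer. The same holds with $8$-layers if $M$ has no \mkt-minor, and with $7$-layers if it has no \mkt- or \pg-minor.
\end{lemma}

\begin{proof}
By induction on the rank, it is enough to find a flat whose contraction is a layer. It is also enough to find a non-empty proper flat whose contraction is simple.

If $M$ has no proper separation of order at most one, let $M_1=M$ and choose any $g\in M$. Otherwise take such a separation $(X,Y)$, with $\dim Y$ least and with $X$ spanned by $M\cap X$. Let $M_1$ consist of $M\cap Y$ and the guts. Let $g$ be the point in the guts, or any element of $M_1$ if there is none. In each case $M_1$ is a $3$-connected minor of $M$. Its contraction by a flat containing $g$ is also a contraction of $M$ by a flat. So we are done if $r(M_1)\leq2$, or if $g$ is in no triangle of $M_1$. Let $T$ be a triangle containing $g$.

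If $M_1$ is vertically $4$-connected, put $J=M_1$ and $L=T$. Otherwise take a proper separation $(A,B)$ of $M_1$ of order two, with $T\subseteq A$ and $B$ minimal. Put $L=A\cap B$ and $J=(M_1\cap B)\cup L$. Then $J$ is a vertically $4$-connected minor of $M$, by Proposition~\ref{fill}, and $J/L$ is a contraction of $M$ by a flat. If $J/L$ has rank $\rho$, then it has $3\rho+\eps(J)$ elements.

Suppose that $\eps(J)\leq1$. We can assume that $J/L$ has a parallel pair $\{a,a'\}$. The matroid $K=J/L\backslash a'$ has at most $3\rho$ elements. So the maximum of $|F|-3r(F)$ over its flats is attained by a proper flat $F$. Every set $S$ in $K/F$ satisfies $|S|\leq3r_{K/F}(S)$. By Edmonds' covering theorem, $K/F$ is a union of three independent sets. After contracting $F$, the element $a'$ is a loop or is parallel to $a$. So we obtain a layer of type (L2).

Now suppose that $\eps(J)\geq2$. It suffices to find a small cocircuit of $J$ disjoint from $L$. If $J$ is $K_5$-free, then it is sporadic, by Theorem~\ref{main}. In $C_{12}$, each plane through $L$ misses six elements. In $G_{15}$, with $L=\{12,34,56\}$, the sum of the first, third, and fifth coordinates vanishes on $L$ and has support of size six.

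If $J$ has no \mkt-minor, we use \cite[Theorem~1.1]{MRW10}. It says that an internally $4$-connected binary matroid with no \mkt-minor is cographic, a M\"obius matroid, or one of eighteen listed matroids. All of those with rank $r\geq5$ have at most $3r-2$ elements. So $J$ has rank four. Every cocircuit disjoint from $L$ has at most eight elements, and one has at most seven unless $J\cong\pg$.
\end{proof}

The use of three independent sets comes from Jaeger \cite{Jae76}. DeVos \cite{DeV00} proved a choosability version of the $8$-flow theorem by the polynomial method, which we also use.

\begin{proof}[Proof of Theorem~\ref{poly}]
Let $q$ be $8$ or $16$, as appropriate. We must show that $P(M)$ is not in the ideal $(z_1^q,\ldots,z_r^q)$. This ideal is invariant under linear changes of variables. If $F$ is a flat, choose variables so that the first $r(F)$ of them span the forms in $F$. The part of $P(M)$ of highest degree in the remaining variables is $P(M|F)P(M/F)$, a product of polynomials in disjoint sets of variables. So by Lemma~\ref{layers} it suffices to treat a $(q-1)$-layer $K$.

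Type (L1) is immediate. For type (L2), let $K$ have rank $\rho$. Extend the independent sets to bases $B_1,B_2,B_3$, numbered so that any further element is parallel to a member of $B_2$. Let $P_i$ be the product of the forms in $B_i$. Then $P(K)$ divides $P_1P_2^2P_3^4$. The coefficient of $z_1\cdots z_\rho$ in $P_i$ is a permanent, which in characteristic two is a determinant, and so equals one. Considering exponents modulo two, and then modulo four, shows that the coefficient of $(z_1\cdots z_\rho)^7$ in $P_1P_2^2P_3^4$ is the product of these three coefficients. So this polynomial is not in the ideal, and neither is $P(K)$.
\end{proof}

The last step uses a recolouring of the kind that is standard in counting nowhere-zero flows.

\begin{proof}[Proof of Theorem~\ref{count}]
Identify $\gf{2}^3$ with \gf{8}, and take the chain from Lemma~\ref{layers}. Suppose that $\Phi$ has been defined on $\spn{F_{i-1}}$, and let $K=(M|F_i)/F_{i-1}$ have rank $\rho$. It suffices to find $2^{\rho/2}$ extensions to $\spn{F_i}$ that avoid $f$ on $E(K)$. For type (L1), at most six of the eight extensions fail.

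For type (L2), regard $\prod_{x\in E(K)}(\Phi(x)+f(x))$ as a polynomial in the $\rho$ new values of $\Phi$. Its part of highest degree is $P(K)$. So the last proof and the Combinatorial Nullstellensatz give one extension $\Phi$. Choose a non-zero $a\in\gf{8}$ for which $S=\{x\in E(K):\Phi(x)+f(x)=a\}$ is smallest. Let $\psi$ be any \gf{2}-valued functional on $\spn{F_i}$ that vanishes on $F_{i-1}\cup S$. Then $\Phi+a\psi$ is also an extension that avoids $f$. These functionals form a space of dimension at least $\rho-\lfloor(3\rho+1)/7\rfloor\geq\rho/2$.
\end{proof}

\begin{thebibliography}{MRW17}

\bibitem[AGR16]{AGR16} B.~Albar, D.~Gon\c{c}alves, and J.~L. Ram\'irez Alfons\'in. Detecting minors in matroids through triangles. arXiv:1412.4982.

\bibitem[Alo99]{Alo99} N.~Alon. Combinatorial Nullstellensatz. \emph{Combin. Probab. Comput.} 8 (1999), 7--29.

\bibitem[ANS84]{ANS84} T.~Asano, T.~Nishizeki, and P.~D. Seymour. A note on nongraphic matroids. \emph{J. Combin. Theory Ser. B} 37 (1984), 290--293.

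\bibitem[CZ17]{CZ17} J.~P. Costalonga and X.~Zhou. Triangle-roundedness in matroids. arXiv:1711.01618.

\bibitem[DeV00]{DeV00} M.~DeVos. Matrix choosability. \emph{J. Combin. Theory Ser. A} 90 (2000), 197--209.

\bibitem[Jae76]{Jae76} F.~Jaeger. On nowhere-zero flows in multigraphs. \emph{Congr. Numer.} 15 (1976), 373--378.

\bibitem[Kun86]{Kun86} J.~P.~S. Kung. Growth rates and critical exponents of classes of binary combinatorial geometries. \emph{Trans. Amer. Math. Soc.} 293 (1986), 837--859.

\bibitem[Kun87]{Kun87} J.~P.~S. Kung. Excluding the cycle geometries of the Kuratowski graphs from binary geometries. \emph{Proc. London Math. Soc.} (3) 55 (1987), 209--242.

\bibitem[MRW10]{MRW10} D.~Mayhew, G.~Royle, and G.~Whittle. The internally $4$-connected binary matroids with no $M(K_{3,3})$-minor. \emph{Mem. Amer. Math. Soc.} 208 (2010), no.~981.

\bibitem[MRW17]{MRW17} D.~Mayhew, G.~Royle, and G.~Whittle. Excluding Kuratowski graphs and their duals from binary matroids. \emph{J. Combin. Theory Ser. B} (2017). arXiv:0902.0198.

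\bibitem[NNR23]{NNR23} P.~Nelson, S.~Norin, and F.~Rivera Omana. On the density of matroids omitting a complete-graphic minor. arXiv:2306.15061.

\bibitem[Oxl11]{Oxl11} J.~Oxley. \emph{Matroid theory}, second edition. Oxford University Press, 2011.

\bibitem[Sey80]{Sey80} P.~D. Seymour. Decomposition of regular matroids. \emph{J. Combin. Theory Ser. B} 28 (1980), 305--359.

\bibitem[WW80]{WW80} P.~N. Walton and D.~J.~A. Welsh. On the chromatic number of binary matroids. \emph{Mathematika} 27 (1980), 1--9.

\end{thebibliography}

\end{document}
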